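\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\lin}{{\rm lin}}
\newcommand{\simu}{{\rm sim}}

\title{Hall rays on planar curves\\ and approximation by quadratic irrationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

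\begin{abstract}
\noindent
We prove an analogue of Hall's theorem for the approximation of real numbers by
algebraic numbers $\alpha$ of degree at most two: every small enough positive
number is the exact value of $\liminf H(\alpha)^3|\xi-\alpha|$ for some real
$\xi$. We also prove that the Lagrange spectra of simultaneous and of dual
approximation contain a Hall ray on every nondegenerate planar curve. In all
three cases, the Hausdorff dimension of the level sets tends to $1$ as the level
tends to $0$. These results follow from a theorem prescribing the asymptotic
behaviour of diagonal trajectories of lattices which start on a curve.
\end{abstract}

\section{Introduction}

Let $\xi$ be a real number which is neither rational nor quadratic. Write
$H(\alpha)$ for the naive height of an algebraic number $\alpha$, and define the
{\it quadratic approximation constant} of $\xi$ by
$$
c_\alg(\xi)=\liminf_{H(\alpha)\to+\infty}H(\alpha)^3\,|\xi-\alpha|\;,
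$$
where $\alpha$ ranges over the real algebraic numbers of degree at most $2$.
Given an interval $I$, we call the set of values of $c_\alg$ on $I$ the {\it
Davenport--Schmidt spectrum} of $I$. By the Dirichlet-type theorem of Davenport
and Schmidt \cite{DS}, it is bounded when $I$ is. Our first result is the
corresponding analogue of the theorem of Hall \cite{Hal} on the Lagrange
spectrum. All intervals below have nonempty interior.

\begin{theo}[Hall-type theorem for quadratic irrationals]\label{theo:alg}
Let $I$ be a compact interval and $d<1$. There exists $c_0>0$ such that, for
every $c\in[0,c_0]$ and every interval $J\subset I$, the set
$\{\xi\in J: c_\alg(\xi)=c\}$ has Hausdorff dimension at least $d$. In
particular, the Davenport--Schmidt spectrum of $I$ contains an interval
$[0,c_0]$.
\end{theo}

This is a statement about the parabola $\xi\mapsto(\xi,\xi^2)$, and it has
counterparts on all curves. Fix any norm $|\cdot|$ on $\RR^2$. The constants of
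simultaneous and of dual approximation of $x\in\RR^2$ are
$$
c_\simu(x)=\liminf_{q\in\NN,\;q\to+\infty}\;q\min_{p\in\ZZ^2}|qx-p|^2\;,\qquad
c_\lin(x)=\liminf_{q\in\ZZ^2,\;|q|\to+\infty}|q|^2\min_{p\in\ZZ}|q\cdot x-p|\;.
$$

\begin{theo}[Hall-type theorem on curves]\label{theo:curve}
Let $I$ be a compact interval, let $f:I\to\RR^2$ be a smooth curve such that
$\det(f',f'')$ does not vanish, and let $d<1$. There exists $c_0>0$ such that,
for every $c\in[0,c_0]$ and every interval $J\subset I$, each of the sets
$$
\{\xi\in J:c_\simu(f(\xi))=c\}\quad\text{and}\quad
\{\xi\in J:c_\lin(f(\xi))=c\}
$$
has Hausdorff dimension at least $d$.
\end{theo}

Parkkonen and Paulin \cite{PP} proved theorems of Dirichlet, Cusick and Hall
type for the spiraling of geodesics in negative curvature, and deduced results
on the approximation by quadratic irrationals. Their approximants lie in one
orbit of the modular group, and the naive height is replaced by
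$2/|\alpha-\alpha^\sigma|$, where $\alpha^\sigma$ is the Galois conjugate. This
makes the problem one of rank one. The Hall ray in the real case of their
setting is due to Lin \cite{Lin}.

With all quadratic irrationals and the naive height, the problem takes place in
$\SL_3(\RR)/\SL_3(\ZZ)$, and even the positivity of the constants is delicate.
Badziahin and Velani \cite{BV} proved that badly approximable points have full
dimension on planar curves, which settled a problem of Davenport, and
Beresnevich \cite{Ber} treated manifolds and algebraic numbers of higher degree.
These works bound the constants without prescribing them. For points which are
free to move in the whole space, the spectrum was studied recently by Kleinbock
\cite{Kle} and Ward \cite{War}, and Cheung, Wang and Zhang \cite{CWZ} proved
that $c_\simu(\RR^2)$ contains a Hall ray; see also \cite{Wei} for weighted
spectra. Theorem \ref{theo:curve} contains this Hall ray theorem, and solves the
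problem, raised in \cite[\S 1.3]{CWZ}, of finding a Hall ray on a nondegenerate
curve.

\medskip
We deduce both theorems from Theorem \ref{theo:main}, which prescribes the limit
set of a trajectory outside a fixed compact set. As in \cite{PP}, we insert rare
prescribed excursions into a bounded trajectory. The obstacle is that a curve
provides one parameter, whereas the flow has two unstable directions. The second
unstable coordinate is dictated by earlier choices, so that pieces of
trajectories cannot be concatenated at will.

We therefore count the surviving trajectories. In Section \ref{sec:gap}, we
prove a spectral gap for an operator which averages along a single unipotent
direction and kills the trajectories leaving a compact set. Its estimates are of
$L^2$ type, with exceptional sets which are exponentially smaller than the set
of survivors. In Section \ref{sec:main}, the effective equidistribution theorem
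of Yang \cite{Yan} lets us discard these exceptional sets on the curve. The
Diophantine statements are derived in Section \ref{sec:appli}.

We do not determine the endpoints of the Hall rays, and we make no claim in
degree at least $3$, where the method would need an analogue of Yang's theorem.

\section{Preliminaries}\label{sec:prelim}

Let $G=\SL_3(\RR)$, let $X$ be the space of unimodular lattices of $\RR^3$, and
let $m$ be its invariant probability measure. We write $m(F)=\int F\,dm$.
Vectors are denoted by $v=(v_0,v')=(v_0,v_1,v_2)$, and $\|v\|$ is the supremum
norm. For $p\in\RR^2$, let $U(p)\in G$ be the map
$v\mapsto(v_0+p\cdot v',v')$, and let $U^-(p)$ be its transpose. Put
$$
a_t=\diag(e^{2t/3},e^{-t/3},e^{-t/3})\;,\qquad u_s=U(s,0)\;,
$$
so that $a_tU(p)a_{-t}=U(e^tp)$ and $a_tU^-(p)a_{-t}=U^-(e^{-t}p)$. Let
$B=[-\frac12,\frac12]^2$. Fix a compact symmetric neighbourhood $\cO$ of $1$ in
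$G$ containing $U(p)$ and $U^-(p)$ for $\|p\|\le2$. For $K\subset X$, put
$K_j=\cO^jK$.

For $Y$ in the Lie algebra of $G$, let
$D_YF(x)=\frac{d}{d\epsilon}\big|_{\epsilon=0}F(e^{\epsilon Y}x)$. The norms
$\|\cdot\|_{C^r}$ are defined by these derivatives, for $Y$ in a fixed basis. We
denote by $\cS$ the space of real functions on $X$ which are the sum of a
constant and of a smooth function with compact support.

The following lemma is a form of the construction of bounded orbits by Kleinbock
and Margulis \cite{KM}.

\begin{lemm}\label{lem:branch}
Let $K\subset X$ be a compact set whose interior has measure $>3/4$. If
$R=e^\tau$ is a large enough integer, then for all $x\in K_2$ and $k\ge1$, the
set
$$
\{p\in B\;:\;a_{j\tau}U(p)x\in K_2\ \text{ for }1\le j\le k\}
$$
has measure at least $2^{-k}$. The same holds with $a_{-j\tau}U^-(p)$ in place
of $a_{j\tau}U(p)$.
\end{lemm}

\dem Expanding translates of horospheres equidistribute, uniformly for base
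points in a compact set \cite{KM}. So if $\tau$ is large, then for every
$x\in K_2$ at least half of the $p\in B$ satisfy $a_\tau U(p)x\in K$. Cut $B$
into $R^2$ equal squares. At least half of them contain such a $p$, and their
centres $p_1$ satisfy $a_\tau U(p_1)x\in K_1$. Iterate from these points. At
level $j$, we keep a proportion at least $2^{-j}$ of the squares of side
$R^{-j}$, and every $p$ in a kept square satisfies
$a_{j\tau}U(p)x\in U(B)K_1\subset K_2$. The second case is symmetric. \cqfd

These sets are compact and decrease with $k$. Hence, for every compact set
$K^0\subset X$, there is a compact set $K^1$ such that
\begin{equation}\label{eq:bounded}
\forall\,x\in K^0,\ \exists\,p,q\in B,\ \forall\,t\ge0,\qquad
a_tU(p)x\in K^1\ \text{ and }\ a_{-t}U^-(q)x\in K^1\;.
\end{equation}

In Theorem \ref{theo:curve}, we may cut the curve into finitely many arcs,
reparametrize them, and exchange the coordinates, which only changes the norm.
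So we assume from now on that $f(\xi)=(\xi,g(\xi))$, where $g''$ does not vanish
on $I$. Define
$$
M(\xi)=\begin{pmatrix}1&g'(\xi)\\0&1\end{pmatrix},\qquad
T(\xi)=\diag(1,M(\xi))\,U(f(\xi))\;,\qquad \Lambda(\xi)=T(\xi)\ZZ^3\;.
$$
Number the rows and columns from $0$ to $2$, and let $E_{ij}$ be the elementary
matrices. Then $T(\xi+h)T(\xi)^{-1}=(1+O(h^2)E_{02}+O(h)E_{12})\,u_h$.
Therefore, for $t\ge0$ and $|s|\le2$,
\begin{equation}\label{eq:tangent}
a_t\Lambda(\xi+e^{-t}s)=b\,u_s\,a_t\Lambda(\xi)\;,\qquad
b=1+O(e^{-t})E_{02}+O(e^{-t})E_{12}\;.
\end{equation}

\begin{theo}[Yang \cite{Yan}]\label{theo:yang}
There exist $\eta>0$ and $r\ge1$ with the following property. For every compact
set $K\subset X$, there is $C>0$ such that, for all $t\ge0$, all intervals
$J\subset I$ and all smooth $F$ supported in $K$,
$$
\Big|\int_JF(a_tU(f(\xi))\ZZ^3)\,d\xi-|J|\,m(F)\Big|\le
Ce^{-\eta t}\|F\|_{C^r}\;.
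$$
\end{theo}

This is \cite[Cor.~1.6]{Yan}, up to inverse transposition and a permutation of
the coordinates. It is stated there for $J=I$. Its proof cuts $I$ into pieces of
length $e^{-t/2}$, and obtains the estimate for the average over each piece,
outside a subset of $I$ of exponentially small measure. Summing over the pieces
contained in $J$ gives the above form.

Cut $J$ into intervals of length about $e^{-\eta t/2}$, and freeze $M(\xi)$ on
each of them. After decreasing $\eta$, we may assume that $\eta\le1$ and that,
under the same hypotheses,
\begin{equation}\label{eq:equid}
\Big|\int_JF(a_t\Lambda(\xi))\,d\xi-|J|\,m(F)\Big|\le
Ce^{-\eta t}\|F\|_{C^r}\;.
\end{equation}

\section{The spectral gap of the killed averaging operator}\label{sec:gap}

\subsection{An anisotropic norm}

Let $H\simeq\SL_2(\RR)$ be the upper left block of $G$. Let
$Y_0=\diag(\frac12,-\frac12,0)$ and $h^t=e^{tY_0}$. Denote by $D_0,D_+,D_-$ the
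derivatives along $Y_0,E_{01},E_{10}$. For $F\in\cS$, define
$$
\|F\|_*=\|F\|_2+\inf\big\{\|F_0\|_2+\|F_1\|_2\;:\;F_0,F_1\in\cS,\
D_-F=F_0+D_0F_1\big\}\;.
$$
Thus we ask for one derivative in the stable direction of $H$, but allow the
loss of one derivative in its neutral direction. Multiplication by any
$\psi\in\cS$ is bounded for this norm, since
$$
D_-(\psi F)=\big((D_-\psi)F+\psi F_0-(D_0\psi)F_1\big)+D_0(\psi F_1)\;.
$$
For $\chi\in C_c^\infty(\RR)$, let $P^\chi_tF(x)=\int F(a_tu_sx)\chi(s)\,ds$.

The use of anisotropic norms is classical in hyperbolic dynamics, see for
instance \cite{BKL}. The idea of deriving a differential equation from the
Casimir operator, in the next proof, comes from Ratner \cite{Rat} and Burger
\cite{Bur}.

\begin{lemm}\label{lem:decay}
For all $t\ge1$ and all $F\in\cS$ with $m(F)=0$, we have
$\|P^\chi_tF\|_*\le C_\chi\,e^{-t/3}\|F\|_*$.
\end{lemm}

\dem The element $a_th^{-t}$ commutes with $H$, and so acts isometrically for
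$\|\cdot\|_*$. We may thus replace $P_t^\chi$ by
$Q^\chi F(x)=\int F(h^tu_sx)\chi(s)\,ds$. Assume that $\|F\|_*\le1$, and write
$D_-F=F_0+D_0F_1$ with $\|F_0\|_2,\|F_1\|_2\le2$. Differentiating, and
integrating by parts, gives
\begin{equation}\label{eq:comm}
Q^\chi D_0=\partial_tQ^\chi\;,\qquad Q^\chi D_+=-e^{-t}Q^{\chi'}\;.
\end{equation}

We first bound $y(t)=Q^\chi F$ in $L^2$. The representation $L^2_0(X)$ has no
nonzero vector fixed by $\exp(\RR E_{02}+\RR E_{12})$, by Moore's theorem. Its
restriction to $H$ is hence tempered \cite[Ch.~V, Thm.~3.3.1]{HT}. So the
Casimir operator $\Delta=D_0^2+D_0+D_+D_-$ of $H$, which is essentially
self-adjoint and commutes with $Q^\chi$, has its spectrum on $L^2_0(X)$
contained in
$$
]-\infty,-\tfrac14]\;\cup\;\{j(j+1)\;:\;j=0,\tfrac12,1,\tfrac32,\dots\}\;.
$$
With $G_i(t)=Q^{\chi'}F_i$, which is bounded in $L^2$, Equation \eqref{eq:comm}
gives
$$
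y''+y'-\Delta y=e^{-t}(G_0+G_1')=e^{-t}(G_0+G_1)+(e^{-t}G_1)'\;.
$$
Let $\zeta$ be a smooth function, equal to $0$ for $t\le0$ and to $1$ for
$t\ge1$. Since $y$ is bounded in $L^2$ and
$2\zeta'y'=(2\zeta'y)'-2\zeta''y$, the function $\tilde y=\zeta y$ satisfies
$$
\tilde y''+\tilde y'-\Delta\tilde y=V_0+V_1'\;,
$$
where $V_0,V_1$ vanish for $t\le0$ and are $O(e^{-t})$ in $L^2$. We solve this
equation using the spectral decomposition of $\Delta$.

At the spectral value $-\frac14-\omega^2$, the fundamental solution supported in
$t\ge0$ is $\gamma(t)=e^{-t/2}\sin(\omega t)/\omega$. Both $|\gamma|$ and
$|\gamma'|$ are at most $(1+t)e^{-t/2}$, uniformly in $\omega$. On this part of
the spectrum, $\tilde y=\gamma*V_0+\gamma'*V_1$.

At the spectral value $j(j+1)$, take the fundamental solution $\gamma$ equal to
$-e^{-(j+1)t}/(2j+1)$ for $t\ge0$ and to $-e^{jt}/(2j+1)$ for $t\le0$. Both
$|\gamma|$ and $|\gamma'|$ are at most $\min\{1,e^{-t}\}$. The difference
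between $\tilde y$ and $\gamma*V_0+\gamma'*V_1$ is a bounded solution on $\RR$
of the homogeneous equation, so it is constant. This constant is zero. Indeed
$\|y(t)\|_2=\|\int F(u_{e^ts}\,\cdot\,)\chi(s)\,ds\|_2$ tends to $0$ as
$t\to+\infty$, by the mean ergodic theorem.

In both cases the bounds are uniform in the spectral parameter, and we obtain
\begin{equation}\label{eq:L2}
\|Q^\chi F\|_2\le C_\chi e^{-t/3}\qquad(t\ge1)\;.
\end{equation}

Next, conjugation by $h^tu_s$ maps $Y_0$ to $Y_0-se^tE_{01}$, and $E_{10}$ to
$e^{-t}E_{10}+2sY_0-s^2e^tE_{01}$. By Equation \eqref{eq:comm}, it follows that
$$
D_0Q^\chi=Q^\chi D_0+Q^{(s\chi)'}\;,\qquad
D_-Q^\chi=e^{-t}Q^\chi D_-+2Q^{s\chi}D_0+Q^{(s^2\chi)'}\;.
$$
Therefore
$$
D_-Q^\chi F=\Big(e^{-t}Q^\chi F_0-e^{-t}Q^{(s\chi)'}F_1-Q^{(s^2\chi)'}F\Big)
+D_0\Big(e^{-t}Q^\chi F_1+2Q^{s\chi}F\Big)\;.
$$
Both brackets are $O(e^{-t/3})$ in $L^2$, by Equation \eqref{eq:L2} applied to
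$(s^2\chi)'$ and $s\chi$. \cqfd

\subsection{Killing the trajectories which leave a compact set}

Fix a smooth probability density $\rho$ supported in $[-1,1]$, a compact set $K$
as in Lemma \ref{lem:branch}, and a smooth compactly supported function
$\varphi:X\to[0,1]$ equal to $1$ on $K_5$. For a large integer $R=e^\tau$,
define
$$
P=P^\rho_\tau\;,\qquad \cL F=P(\varphi F)\;.
$$
Treating a hole as a perturbation of an operator with a spectral gap is standard
for open systems, see \cite{KL}.

\begin{prop}\label{prop:gap}
If $R$ is large enough, there exist $\lambda\in[\frac12,1]$ and a
$\|\cdot\|_*$-bounded linear form $\nu$ on $\cS$ such that $\nu(1)=1$,
$\nu\circ\cL=\lambda\nu$ and
$$
\|\cL F\|_*\le R^{-1/4}\|F\|_*\quad\text{whenever }\nu(F)=0\;.
$$
The functions $h_k=\lambda^{-k}\cL^k1$ satisfy $\|h_k-1\|_*\le\frac12$ and
$\|h_{k+1}-h_k\|_*\le8^{-k}$.
\end{prop}

\dem We work in the completion of $\cS$. The operator
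$\Pi_0F=m(\varphi F)/m(\varphi)$ is a rank one projection onto the constants,
independent of $R$, and $\frac34<m(\varphi)<1$. By Lemma \ref{lem:decay},
$$
\cL=m(\varphi)\Pi_0+O(R^{-1/3})\;.
$$
Integrating the resolvent on a small circle around $m(\varphi)$, we see that
$\cL$ has a simple real eigenvalue $\lambda=m(\varphi)+O(R^{-1/3})$, with
spectral projection $\Pi=\Pi_0+O(R^{-1/3})$. Since $\Pi1\ne0$, we may define
$\nu$ by $\Pi F=\nu(F)\,\Pi1$. If $\nu(F)=0$, then $\Pi_0F$, and hence $\cL F$,
has norm $O(R^{-1/3})\|F\|_*$.

Finally, $h_1-1$ lies in the kernel of $\nu$ and has norm $O(R^{-1/3})$. We have
$h_{k+1}-h_k=\lambda^{-k}\cL^k(h_1-1)$, and $R^{-1/4}/\lambda\le\frac18$ for $R$
large. \cqfd

\subsection{Inserting an excursion}

Let $R$ be large enough for Lemma \ref{lem:branch} and for the above proof. Let
$y\in X$ and $j_0\ge1$ be such that $a_{j\tau}y\in K$ for $|j|\ge j_0$. Given
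$\ell\ge j_0$ and a smooth compactly supported function $\beta:X\to[0,1]$, put
\begin{equation}\label{eq:block}
\psi_j=1\ \ (|j|<j_0)\;,\qquad \psi_j=\varphi\ \ (j_0\le j<\ell)\;,\qquad
\psi_\ell=\varphi\beta\;.
\end{equation}
The operator
$\cM F=P(\psi_{1-j_0}P(\psi_{2-j_0}\cdots P(\psi_\ell F)\cdots))$ is bounded for
$\|\cdot\|_*$. By Proposition \ref{prop:gap}, there exists $\kappa\in\RR$ such
that $\nu(\cM h_k)=\kappa+O(8^{-k})$.

\begin{prop}\label{prop:insert}
For every open neighbourhood $V$ of $y$, we can choose $\ell$ and $\beta$ such
that $\kappa>0$ and $a_{-\ell\tau}u_\sigma(\supp\beta)\subset V$ for
$|\sigma|\le2$.
\end{prop}

\dem Let $\beta_0:X\to[0,1]$ be smooth, compactly supported in $V$, and equal to
$1$ near the closure of a neighbourhood $V'$ of $y$. Let
$\beta(x)=\beta_0(a_{-\ell\tau}x)$. Note that
$a_{-\ell\tau}u_\sigma=u_{\sigma R^{-\ell}}a_{-\ell\tau}$. So for $\ell$ large,
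the required inclusion holds, and $\beta=1$ on $u_\sigma a_{\ell\tau}V'$ for
$|\sigma|\le2$. We also take $\ell$ large enough, and a neighbourhood
$Z\subset\cO$ of $1$ in the centralizer of $(a_t)$ small enough, for
$$
(q,z,p)\mapsto x=U^-(q)\,z\,U(p)\,y
$$
to embed $R^{-\ell}B\times Z\times R^{-\ell}B$ into $V'$. In these coordinates,
$m$ is comparable to the product measure.

We claim that there exists $\epsilon>0$ such that, for every $k$,
\begin{equation}\label{eq:crude}
m\big\{x\in V'\;:\;a_{j\tau}x\in K_4\ \text{ for }j_0\le|j|\le\ell+k\big\}\ge
\epsilon\,4^{-k}\;.
\end{equation}
Indeed, $a_{j\tau}U(p)y\in K_1$ for $j_0\le j\le\ell$. By Lemma
\ref{lem:branch} applied to $a_{\ell\tau}y$, a proportion at least $2^{-k}$ of
the $p$ also satisfy $a_{j\tau}U(p)y\in K_2$ for $\ell<j\le\ell+k$. For these
$p$, the conditions with $j>0$ hold for all $q$ and $z$, since
$a_{j\tau}x\in\cO^2a_{j\tau}U(p)y$. Now fix $z$ and $p$, and let $y'=zU(p)y$.
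Then $a_{-j\tau}y'\in K_2$ for $j\ge j_0$, so that $a_{-j\tau}x\in K_3$ for
$j_0\le j\le\ell$. By Lemma \ref{lem:branch} applied to $a_{-\ell\tau}y'$, a
proportion at least $2^{-k}$ of the $q$ satisfy the remaining conditions.
Fubini's theorem proves the claim.

Consider the chain $x_{j+1}=a_\tau u_{s_{j+1}}x_j$ for $-j_0-k\le j<\ell+k$,
with initial law $m$ and independent increments $s_j$ of density $\rho$. Put
$\psi_j=\varphi$ for the indices not covered by Equation \eqref{eq:block}. Then
$m(\cL^k\cM\cL^k1)$ is the expectation of the product of the $\psi_j(x_j)$ for
$-j_0-k<j\le\ell+k$. The point $x=a_{-(\ell+k)\tau}x_{\ell+k}$ has law $m$, and
$x_j=u_{\sigma_j}a_{j\tau}x$ with $|\sigma_j|\le2$. So the product equals $1$
when $x$ belongs to the set in Equation \eqref{eq:crude}. Together with
Proposition \ref{prop:gap}, this gives
$$
\epsilon\,4^{-k}\le m(\cL^k\cM\cL^k1)
=\lambda^{2k}\big(\kappa\,m(h_k)+O(8^{-k})\big)\;.
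$$
Since $\lambda\le1$ and $m(h_k)>0$, this is impossible for large $k$ if
$\kappa\le0$. \cqfd

\section{Prescribing limit sets along a curve}\label{sec:main}

Denote by $\Omega(\xi)$ the set of accumulation points of $a_t\Lambda(\xi)$ as
$t\to+\infty$.

\begin{theo}\label{theo:main}
For every compact set $K\subset X$ and every $d\in\;]0,1[\,$, there exists a
compact set $K'\subset X$ with the following property. Let $y:I\to X$ be a
continuous map such that, for some $t_0$, we have $a_ty(\xi)\in K$ for all
$\xi\in I$ and $|t|\ge t_0$. Then, for every interval $J\subset I$, the set of
$\xi\in J$ such that $(a_t\Lambda(\xi))_{t\ge0}$ is bounded and
$$
y(\xi)\in\Omega(\xi)\subset K'\cup\{a_ty(\xi):t\in\RR\}
$$
has Hausdorff dimension at least $d$.
\end{theo}

The set $K'$ depends neither on $y$ nor on $t_0$. The rest of this section is
devoted to the proof.

\subsection{The constants and the random construction}

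Enlarge $K$ so that its interior has measure $>3/4$, and choose $\varphi$ as in
Section \ref{sec:gap}. With $\eta$ and $r$ as in Equation \eqref{eq:equid}, put
$A=r+1$ and $\theta=\eta/(24A)$. The adjoint action of $a_\tau u_s$ has norm
$O(R)$ for $|s|\le1$. We may hence fix $R$ so large that the results of Section
\ref{sec:gap} hold, and that
\begin{equation}\label{eq:R}
\|\cL F\|_{C^r}\le R^A\|F\|_{C^r}\;,\qquad
\min\{R^{\theta/4},\,R^{\eta/8},\,R^{(1-d)/2}\}\ge8\;.
\end{equation}
Define $K'=\bigcup_{0\le t\le\tau}a_t\,\cO^2\supp\varphi$.

Now let $y$ and $J$ be given. We may assume that $J$ is compact. Fix an integer
$j_0\ge\max\{1,t_0/\tau\}$. Below, the constants $C$ and the implied ones may
depend on all these data, but not on the large integer $k_0$ nor on the family
of intervals that we now introduce.

Consider any countable family of intervals, whose lengths are at most
$R^{-k_0-1}$ and have sum of $d$-th powers at most $1$. We shall find a point of
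$J$ which has the required properties and belongs to none of these intervals. As
a set of dimension less than $d$ can be covered by such a family, this will
prove the theorem. For $k>k_0$, let $E_k$ be the open $3R^{-k}$-neighbourhood of
the union of the intervals of the family with length in $]R^{-k-1},R^{-k}]$.
There are at most $R^{(k+1)d}$ of them, so $E_k$ has measure $O(R^{-(1-d)k})$.

Let $\xi_{k_0}$ be uniformly distributed in the middle half of $J$. With
independent variables $s_k$ of density $\rho$, define
$$
\xi_{k+1}=\xi_k+R^{-k}s_{k+1}\;,\qquad x_k=a_{k\tau}\Lambda(\xi_k)\;.
$$
Let $\cF_k$ be the $\sigma$-algebra generated by the choices up to step $k$. For
$k_0$ large, $\xi_k$ stays in $J$, and its law has density at most $2/|J|$. In
particular,
\begin{equation}\label{eq:holes}
\mathbb P(\xi_k\in E_k)\le CR^{-(1-d)k}\;.
\end{equation}
By Equation \eqref{eq:tangent}, we have
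$\EE[F(x_{k+1})\,|\,\cF_k]=PF(x_k)+O(R^{-k}\|F\|_{C^1})$. By iteration, for all
$n\ge1$,
\begin{equation}\label{eq:markov}
\EE\Big[F(x_{k+n})\prod_{i=1}^n\varphi(x_{k+i})\;\Big|\;\cF_k\Big]
=\cL^nF(x_k)+O\big(R^{-k+An}\|F\|_{C^r}\big)\;.
\end{equation}

A {\it scheme} is a sequence $(w_k)_{k>k_0}$ of random variables with values in
$[0,1]$, where $w_k$ is $\cF_k$-measurable. We write $W_k=w_{k_0+1}\cdots w_k$
and $Z_k=\EE W_k$. The step $k$ is {\it ordinary} if
$w_k=\varphi(x_k)\mathbf 1_{\xi_k\notin E_k}$. An integer $k$ is {\it settled}
if $k-\lfloor\theta k\rfloor\ge k_0$ and all the steps in
$]k-\lfloor\theta k\rfloor,k]$ are ordinary.

\subsection{The distribution of the survivors}

\begin{lemm}\label{lem:forget}
Let $k$ be settled. Let $F\in\cS$ and $D>0$ satisfy $\|F\|_\infty\le D$,
$\|F\|_*\le D$ and $\|F\|_{C^r}\le DR^{2A\theta k}$. Then
$$
\big|\,\EE[W_kF(x_k)]-\nu(F)Z_k\,\big|\le CD\,8^{-k}\;.
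$$
\end{lemm}

\dem Subtracting the constant $\nu(F)$, we may assume that $\nu(F)=0$. Let
$n=\lfloor\theta k\rfloor$, so that $k-n\ge k/2$, and let $F^\sharp=\cL^nF$.
Remove the indicator functions from the last $n$ steps by Equation
\eqref{eq:holes}, and apply Equation \eqref{eq:markov}. This gives
$$
\EE[W_kF(x_k)]=\EE[W_{k-n}F^\sharp(x_{k-n})]
+O\big(DR^{-(1-d)k/2}+DR^{-k/2+3A\theta k}\big)\;.
$$
The function $F^\sharp$ is supported in a compact set which depends only on
$\varphi$ and $R$. It satisfies $\|F^\sharp\|_2\le CDR^{-n/4}$ by Proposition
\ref{prop:gap}, and $\|F^\sharp\|_{C^r}\le CDR^{3A\theta k}$. We bound $W_{k-n}$
by $1$, use the Cauchy--Schwarz inequality, and apply Equation \eqref{eq:equid}
to $(F^\sharp)^2$:
$$
\big|\EE[W_{k-n}F^\sharp(x_{k-n})]\big|\le
C\big(\|F^\sharp\|_2+R^{-\eta k/4}\|F^\sharp\|_{C^r}\big)\le
CD\big(R^{-\theta k/4}+R^{-\eta k/8}\big)\;.
$$
We used that $3A\theta=\eta/8$. All the errors are $O(D\,8^{-k})$ by Equation
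\eqref{eq:R}. \cqfd

Suppose that $k_1$ is settled and that all later steps are ordinary. Then every
$k\ge k_1$ is settled. Equations \eqref{eq:holes} and \eqref{eq:markov}, and
Lemma \ref{lem:forget} with $F=\cL1$, give $Z_{k+1}=\lambda Z_k+O(8^{-k})$.
Since $\lambda\ge\frac12$, the {\it mass}
$\mu=\lim_{k\to+\infty}\lambda^{-k}Z_k$ of the scheme exists, and
\begin{equation}\label{eq:mass}
|\mu-\lambda^{-k_1}Z_{k_1}|\le C\,4^{-k_1}\;.
\end{equation}
In particular, every scheme with only finitely many non-ordinary steps has a
mass.

\begin{lemm}\label{lem:start}
If $k_0$ is large enough, the scheme all of whose steps are ordinary has
positive mass.
\end{lemm}

\dem Let $n=\lfloor2\theta k_0\rfloor$. The integer $k_1=k_0+n\le2k_0$ is
settled for $k_0$ large. By Equations \eqref{eq:holes}, \eqref{eq:markov} and
\eqref{eq:equid}, we have $Z_{k_1}=m(\cL^n1)+O(8^{-k_0})$. Hence, by Equation
\eqref{eq:mass},
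$$
\mu=\lambda^{-k_0}m(h_n)+O(2^{-k_0})\ge\tfrac12-O(2^{-k_0})\;.
$$
The result follows. \cqfd

We now fix such a $k_0$.

\begin{lemm}\label{lem:continue}
Consider a scheme with finitely many non-ordinary steps and with mass $\mu>0$.
Let $\psi_{1-j_0},\dots,\psi_\ell$ be given by Proposition \ref{prop:insert}. If
$N$ is large enough, then the scheme obtained by putting
$$
w_{N+j}=\psi_j(x_{N+j})\,\mathbf 1_{\xi_{N+j}\notin E_{N+j}}\qquad
(-j_0<j\le\ell)
$$
has positive mass.
\end{lemm}

\dem Let $k=N-j_0$, $n=\lfloor2\theta k\rfloor$ and $k_1=N+\ell+n$. For $N$
large, $k$ is settled for the old scheme, $k_1$ is settled for the new one, and
$k_1\le2k$. The function $F=\cM\cL^n1=\lambda^n\cM h_n$ satisfies the hypotheses
of Lemma \ref{lem:forget}, with $D$ independent of $N$. Let $Z'_{k_1}$ refer to
the new scheme. We argue as for Equation \eqref{eq:markov}, remove the indicator
functions by Equation \eqref{eq:holes}, and apply Lemma \ref{lem:forget}. With
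constants now also depending on the $\psi_j$, this gives
$$
Z'_{k_1}=\EE[W_kF(x_k)]+O(8^{-k})=\lambda^n\nu(\cM h_n)Z_k+O(8^{-k})\;.
$$
By Equation \eqref{eq:mass}, the new mass is
$\lambda^{-\ell-j_0}\,\nu(\cM h_n)\,\lambda^{-k}Z_k+O(2^{-k})$. As
$N\to+\infty$, this tends to $\lambda^{-\ell-j_0}\kappa\mu>0$. \cqfd

\subsection{End of the proof of Theorem \ref{theo:main}}

Start with the scheme of Lemma \ref{lem:start}. For $i=1,2,\dots$, we modify it
twice, always beyond the steps already modified, and keep its mass positive.

First, cut $J$ into finitely many closed intervals of length at most $1/i$, and
choose an unmodified step $k$ with $R^{-k}\le1/i$. Multiplying $w_k$ by the
indicator function of the event that $\xi_k$ lies in one of these intervals
gives finitely many schemes, whose masses add up to the previous mass. Keep one
with positive mass, and let $\xi^{(i)}$ be a point of the corresponding
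interval.

Second, apply Proposition \ref{prop:insert} to the lattice $y(\xi^{(i)})$ and to
the ball $V_i$ of radius $1/i$ around it, for a fixed distance on $X$. Insert
the resulting block at a large time $N_i$ by Lemma \ref{lem:continue}.

In the final scheme, $Z_k>0$ for every $k$. Indeed, $Z_k$ is eventually
unchanged by the modifications, and it is nonincreasing in $k$ for each scheme.
So the supports of the $W_k$ form a decreasing sequence of nonempty closed
subsets of the compact space of the parameters $(\xi_{k_0},s_{k_0+1},\dots)$.
Choose a point in their intersection, and let $\xi=\lim\xi_k\in J$. Then
$|\xi-\xi_k|\le2R^{-k}$ for all $k$, and $|\xi-\xi^{(i)}|\le3/i$ for all $i$.

The sets $E_k$ are open, so $\xi_k\notin E_k$ for all $k>k_0$. Hence $\xi$
belongs to no interval of the given family. By Equation \eqref{eq:tangent},
$$
a_{k\tau}\Lambda(\xi)=b_k\,u_{\sigma_k}x_k\;,\qquad|\sigma_k|\le2\;,
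$$
where $b_k$ is upper triangular and tends to $1$. If $k$ is large and
$|k-N_i|\ge j_0$ for all $i$, then $x_k\in\supp\varphi$, and therefore
$a_t\Lambda(\xi)\in K'$ for $k\tau\le t\le(k+1)\tau$. At the last step of the
$i$-th block, $x_k$ lies in the support of the function $\beta$ of this block.
Conjugation by $a_{-t}$ with $t\ge0$ does not expand $b_k-1$. So Proposition
\ref{prop:insert} shows that $a_{N_i\tau}\Lambda(\xi)\in b'_iV_i$, where
$b'_i\to1$. As $y$ is continuous,
$$
a_{N_i\tau}\Lambda(\xi)\to y(\xi)\;.
$$
Every large time which is not covered by the previous case is within $j_0\tau$
of some $N_i\tau$. So the trajectory is bounded, it accumulates at $y(\xi)$, and
its accumulation points outside $K'$ lie on the orbit of $y(\xi)$. \cqfd

\section{Applications to Diophantine approximation}\label{sec:appli}

We treat the three constants together. We write $c_\bullet(\xi)$ for
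$c_\alg(\xi)$, $c_\lin(f(\xi))$ or $c_\simu(f(\xi))$. In the first case,
$g(\xi)=\xi^2$, and $\Lambda(\xi)$ is the set of vectors
$(Q(\xi),Q'(\xi),\frac12Q''(\xi))$, where $Q$ ranges over the integral
polynomials of degree at most $2$.

\subsection{The approximation constants in terms of limit sets}

Let $N_\xi(v')$ be the largest absolute value of a coefficient of the polynomial
$x\mapsto v_1(x-\xi)+v_2(x-\xi)^2$. Define
$\Phi_\bullet(\xi,v)=|v_0|\,\omega_\bullet(\xi,v')$, where
$$
\omega_\alg=\frac{N_\xi(v')^3}{|v_1|}\;,\qquad
\omega_\lin=|M(\xi)^{-1}v'|^2\;,\qquad
\omega_\simu=|{}^t\!M(\xi)\,v'|^2\;.
$$
We put $\Phi_\alg=+\infty$ if $v_1=0$. Each $\omega_\bullet$ is homogeneous of
degree $2$ in $v'$, is continuous on $\{v_1\ne0\}$, and is bounded below by a
positive multiple of $\|v'\|^2$, uniformly on $I$. So $\Phi_\bullet$ is
invariant under $(a_t)$. Choosing $t$ such that the two components of $a_tv$
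have the same size, we find $\epsilon_0>0$ such that
\begin{equation}\label{eq:minor}
\Phi_\bullet(\xi,v)\ge\epsilon_0\,\inf_{t\in\RR}\|a_tv\|^3\;.
\end{equation}
Denote by $x^*$ the dual of a lattice $x$, so that $(a_tx)^*=a_{-t}x^*$. Let
$\Omega_\alg(\xi)=\Omega_\lin(\xi)=\Omega(\xi)$ and
$\Omega_\simu(\xi)=\{x^*:x\in\Omega(\xi)\}$. The next lemma is a version of
Dani's correspondence. In the case of $c_\alg$, it is understood that $\xi$ is
neither rational nor quadratic. This is automatic if its trajectory is bounded,
since $\Lambda(\xi)$ then has no nonzero vector with $v_0=0$.

\begin{lemm}\label{lem:dani}
(1) If $w$ belongs to a lattice of $\Omega_\bullet(\xi)$ and $w_0w_1\neq0$, then
$c_\bullet(\xi)\le\Phi_\bullet(\xi,w)$.

\noindent(2) If $(a_t\Lambda(\xi))_{t\ge0}$ is bounded, then
$c_\bullet(\xi)\ge\inf\{\Phi_\bullet(\xi,w):w\in x-\{0\},\
x\in\Omega_\bullet(\xi)\}$.
\end{lemm}

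\dem The vectors of $\Lambda(\xi)$ are the $v=(p+q\cdot f(\xi),M(\xi)q)$, for
which $\Phi_\lin(\xi,v)=|q|^2\,|p+q\cdot f(\xi)|$. If $a_{t_i}v^{(i)}\to w$ with
$t_i\to+\infty$ and $w'\ne0$, then the corresponding $|q|$ tend to $+\infty$,
which gives (1). For (2), take a sequence of vectors $v$ realizing the lower
limit, and $t=3\log|q|$. Along a subsequence, the lattices $a_t\Lambda(\xi)$
converge, and $a_tv$ converges to a nonzero vector $w$ of the limit lattice,
with $\Phi_\lin(\xi,w)=c_\lin(f(\xi))$.

The case of $c_\simu$ is the same. The vectors of $\Lambda(\xi)^*$ are the
$(q,{}^t\!M(\xi)^{-1}(p-qf(\xi)))$, and we apply $a_{-t}$ with
$t=\frac32\log q$.

Let us consider $c_\alg$. In (1), let $a_{t_i}v^{(i)}\to w$, and let $Q_i$ be
the polynomial corresponding to $v^{(i)}$. Its height is equivalent to
$e^{t_i/3}N_\xi(w')$, and it has a real root $\alpha_i$ with
$|\xi-\alpha_i|\sim e^{-t_i}|w_0/w_1|$. Whether or not $Q_i$ is irreducible,
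$H(\alpha_i)$ is at most the height of $Q_i$. As $H(\alpha_i)\to+\infty$, this
gives (1).

For (2), take a sequence of numbers $\alpha$ along which
$H(\alpha)^3|\xi-\alpha|$ tends to $c_\alg(\xi)<+\infty$. The vector $v$
corresponding to the minimal polynomial of $\alpha$ satisfies
$$
v_0+v_1(\alpha-\xi)+v_2(\alpha-\xi)^2=0\;.
$$
Hence $v_0=O(H(\alpha)^{-2})$ and $N_\xi(v')\sim H(\alpha)$. With
$t=3\log H(\alpha)$, a subsequence of the $a_tv$ converges to a vector $w$ of a
lattice $x\in\Omega(\xi)$, with $N_\xi(w')=1$ and $|w_0|=c_\alg(\xi)\,|w_1|$.
The orbit of $x$ is bounded, so $w_0\ne0$. Thus $w_1\neq0$ and
$\Phi_\alg(\xi,w)=c_\alg(\xi)$. \cqfd

\subsection{Orbits with a single deep excursion}

\begin{lemm}\label{lem:excursion}
There exist a compact set $K''\subset X$ and $\epsilon_1>0$ with the following
property. For every $\delta\in\;]0,1[\,$, there is a lattice $y_\delta\in X$
containing a vector $v_\delta=\delta\,\big((1,1,0)+O(\delta^{3/2})\big)$, such
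that

(1) $a_ty_\delta\in K''$ for $|t|$ large enough;

(2) $\|a_tw\|\ge\epsilon_1$ for all $t\in\RR$ and all
$w\in y_\delta-\ZZ v_\delta$.
\end{lemm}

\dem Let $\Xi$ be the unimodular lattice of $\RR^2$ obtained by rescaling the
ring of integers of $\mathbb Q(\sqrt5)$. Its nonzero vectors satisfy
$|\zeta_1\zeta_2|\ge1/\sqrt5$. Let $x\in X$ be generated by $v=\delta(1,1,0)$
and the vectors $\delta^{-1/2}(\zeta_1,0,\zeta_2)$ for $\zeta\in\Xi$. Put
$t_-=3\log\delta$ and $t_+=-\frac32\log\delta$. For $w\in x-\ZZ v$ and
$t_-\le t\le t_+$, we have
$$
\frac1{\sqrt5\,\delta}\le|(w_0-w_1)w_2|\le(e^{-t/3}+e^{2t/3})\|a_tw\|^2
\le\frac2\delta\,\|a_tw\|^2\;,
$$
so that $\|a_tw\|\ge\frac13$. Moreover $\|a_{t_\pm}v\|=1$. By Mahler's
criterion, $a_{t_\pm}x$ lies in a compact set independent of $\delta$.

By Equation \eqref{eq:bounded}, there is $p\in B$ such that the orbit of
$x'=U(e^{-t_+}p)x$ stays in a fixed compact set for $t\ge t_+$. The lattice
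$a_{t_-}x'$ lies in $\cO a_{t_-}x$. So by Equation \eqref{eq:bounded} again,
there is $q\in B$ such that the orbit of $y_\delta=U^-(e^{t_-}q)x'$ stays in a
fixed compact set for $t\le t_-$. It also does for $t\ge t_+$, since then
$a_ty_\delta\in\cO a_tx'$. Let $b=U^-(e^{t_-}q)U(e^{-t_+}p)$ and $v_\delta=bv$.
We have $b=1+O(\delta^{3/2})$, and $a_tba_{-t}\in\cO^2$ for $t_-\le t\le t_+$.
Both assertions follow. \cqfd

\subsection{Proofs of Theorems \ref{theo:alg} and \ref{theo:curve}}

We first consider $c=0$. By Equation \eqref{eq:equid} and approximation by
finite unions of intervals, $\int_SF(a_t\Lambda(\xi))\,d\xi$ tends to
$|S|\,m(F)$ for every measurable set $S\subset I$ and every
$F\in C_c^\infty(X)$. So the set of $\xi$ whose trajectory avoids a given
nonempty open set after a given time has measure zero. Thus $\Omega(\xi)=X$ for
almost every $\xi$, and then $c_\bullet(\xi)=0$ by Lemma \ref{lem:dani} (1).

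Now let $c>0$ be small, and put $\delta=c^{1/3}$. We adjust the depth of the
excursion of $y_\delta$ by the centralizer of the flow, whose freedom is also
exploited in \cite{CWZ}. Define
$$
\varsigma(\xi)=\big(c/\Phi_\bullet(\xi,v_\delta)\big)^{1/2}\;.
$$
This function is continuous on $I$, and converges uniformly to
$\omega_\bullet(\xi,(1,0))^{-1/2}$ as $c\to0$. Let $z(\xi)=\diag(1,S(\xi))$,
where $S(\xi)\in\SL_2(\RR)$ multiplies $v'_\delta$ by $\varsigma(\xi)$ and its
orthogonal line by $1/\varsigma(\xi)$. Then $z(\xi)$ commutes with $(a_t)$, and
for $c$ small it stays in a compact set $\mathcal Z\subset G$ independent of
$c$. Put $y(\xi)=z(\xi)y_\delta$. By construction,
$$
\Phi_\bullet(\xi,n\,z(\xi)v_\delta)=|n|^3c\qquad(n\in\ZZ-\{0\})\;.
$$
By Lemma \ref{lem:excursion} (2) and Equation \eqref{eq:minor}, on all the other
nonzero vectors of $y(\xi)$, the function $\Phi_\bullet(\xi,\cdot)$ is at least
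some $\epsilon_2>0$ independent of $c$ and $\xi$.

Let $K$ be the union of $\mathcal ZK''$ and of the set of its dual lattices. Let
$K'$ be given by Theorem \ref{theo:main} for $K$ and $d$. Neither of them
depends on $c$ or on $J$. By Equation \eqref{eq:minor}, there is $\epsilon_3>0$
such that $\Phi_\bullet\ge\epsilon_3$ on the nonzero vectors of every lattice
whose whole orbit lies in $K'$ or in its dual set. Choose
$c_0\le\min\{\epsilon_2,\epsilon_3\}$ small enough for the above construction,
and let $0<c\le c_0$.

Apply Theorem \ref{theo:main} to the map $y$, or to the map $y^*$ in the case of
$c_\simu$. We obtain a set of $\xi\in J$, of Hausdorff dimension at least $d$,
whose trajectories are bounded and satisfy $y(\xi)\in\Omega_\bullet(\xi)$. The
set $\Omega_\bullet(\xi)$ is invariant under the flow. So each of its lattices
either lies on the orbit of $y(\xi)$, or has its whole orbit in $K'$ or in its
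dual set. Hence the minimum of $\Phi_\bullet(\xi,\cdot)$ on the nonzero vectors
of these lattices is $c$, and it is attained at $z(\xi)v_\delta$, whose first
two coordinates are nonzero. By Lemma \ref{lem:dani}, we have
$c_\bullet(\xi)=c$. \cqfd

\end{document}
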